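\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\const}{\mathrm{H}}
\newcommand{\cV}{\mathrm{V}}
\newcommand{\cD}{\mathrm{D}}
\newcommand{\cP}{\mathrm{P}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Cov}{\mathrm{Cov}}

\begin{document}

\title{Undecidability of spatial mixing in homomorphism spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm can decide, given a finite graph $\const$, whether the uniform specification on $\Hom(\Z^2,\const)$ has a unique Gibbs measure, or whether it has weak spatial mixing. This holds even when $\const$ has a safe symbol, and it also holds for isotropic nearest-neighbour models at positive temperature with no hard constraints. Our models have two competing phases, which coexist exactly when a certain element of a finitely presented group is nontrivial. We also prove that exponential strong spatial mixing is undecidable for finite-range interactions on $\Z^2$ with no hard constraints.
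\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The first question about a spin system is whether it has a phase transition and, if not, how fast it forgets its boundary condition. \emph{Weak spatial mixing (WSM)} and \emph{strong spatial mixing (SSM)} quantify this loss of memory. They underlie rapid mixing of Glauber dynamics \cite{MOS} and deterministic counting algorithms \cite{Weitz}, and much work has gone into criteria for them that can be checked by a finite computation. Dobrushin and Shlosman \cite{DS} showed that, without hard constraints, exponential SSM can always be certified on some finite box. Their theorem does not say how large that box must be.

For the space $\Hom(\mathcal{G},\const)$ of homomorphisms from a board $\mathcal{G}$ to a finite graph $\const$, some questions of this kind have finite answers. Brightwell and Winkler \cite{BW} proved that $\const$ is dismantlable exactly when every board of bounded degree admits some interaction with a unique Gibbs measure. Brice\~no and Pavlov \cite{BP} replaced uniqueness by WSM and gave a hierarchy of combinatorial conditions related to SSM (see also \cite{BBDL}). The strongest of these conditions is the existence of a \emph{safe symbol}, a vertex adjacent to all vertices. In these results the interaction is chosen to make the system mix. They leave open how to recognize whether a \emph{given} specification mixes, for instance the uniform one on $\Hom(\Z^2,\const)$.

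In this work we show that this cannot be done. From any system of linear equations over $\F_2$ we construct a graph $\const$ with a safe symbol for which the following dichotomy holds (Theorem \ref{main}). If a distinguished element $J$ of the \emph{solution group} of the system is trivial, then the uniform specification on $\Hom(\Z^2,\const)$ has exponential WSM. If $J$ is nontrivial, then it has two distinct translation-invariant Gibbs measures. The same dichotomy holds at every sufficiently low positive temperature, where violating a constraint of $\const$ costs one unit of energy. By a theorem of Slofstra \cite{Slofstra}, it is undecidable whether $J$ is trivial. Hence uniqueness of the Gibbs measure, WSM, and uniqueness of the measure of maximal entropy are all undecidable, and the length scale at which mixing sets in has no computable bound. By a different construction, we show that exponential SSM is undecidable for finite-range interactions without hard constraints (Theorem \ref{ssm}). In particular, the size of the Dobrushin--Shlosman box has no computable bound either.

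With arbitrary hard constraints, statements of this kind follow quickly from the undecidability of the domino problem \cite{Berger}. Tilings are also the source of uncomputability for quantum ground states \cite{CPW} and for zero-temperature limits of classical models \cite{GST}. In our setting a tiling cannot be enforced: a safe symbol or a positive temperature produces errors at positive density, and the constraints of a graph $\const$ cannot distinguish the four lattice directions. The fault-tolerant automata of G\'acs \cite{Gacs} do compute in the presence of noise, but they use a preferred direction of time. For homomorphism spaces, the closest result is that of Chandgotia, Gangloff, Hellouin de Menibus and Oprocha \cite{CGHO}, who used finitely presented groups to prove that block gluing classes are undecidable. Gluing properties are automatic when there is a safe symbol. We know of no earlier undecidability theorem for the Gibbs measures of isotropic nearest-neighbour models with a safe symbol or at positive temperature.

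Our graph $\const$ is a Widom--Rowlinson type model, in the spirit of the examples of Burton and Steif \cite{BS}, whose two phases carry slightly different rare decorations. The decorations are taken from the pairs of graphs that Atserias et al.\ \cite{AMR} introduced to study quantum isomorphism. Man\v{c}inska and Roberson \cite{MR} proved that two graphs are quantum isomorphic exactly when they receive equally many homomorphisms from every planar graph. The new point here is that, since $\Z^2$ is planar, this relation can decide a phase transition. When it holds, it acts as an exact symmetry between the two phases. When it fails, one phase gains a positive, though possibly uncomputably small, free energy per site, and we show that this is enough to erase every boundary condition.

The paper is organized as follows. Section \ref{prelim} contains definitions. In Section \ref{planar} we compare homomorphism counts from planar graphs. In Section \ref{model} we define $\const$, state the dichotomy and develop a cluster representation. The two cases of the dichotomy are proved in Sections \ref{coexist} and \ref{weak}. Section \ref{strong} treats SSM, and Section \ref{summary} collects the consequences.

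\section{Definitions and preliminaries}
\label{prelim}

\subsection{Graphs and the square lattice}

A \emph{constraint graph} is a finite graph $\const$, with loops allowed, whose vertex set we denote by $\cV$. For a finite simple graph $K$, we write $\hom(K,\const)$ for the number of homomorphisms from $K$ to $\const$, and $K[U]$ for the subgraph induced by $U$.

On $\Z^2$ we use the graph distance $\dist$. For a finite set $A$, let $\partial A$ be the set of sites at distance $1$ from $A$, and let $E_A$ be the set of edges with an end in $A$. Put $\Lambda_n=[-n,n]^2\cap\Z^2$, and let $Q_N$ be the $N\times N$ grid graph. A \emph{$*$-path} or \emph{$*$-circuit} is allowed to take diagonal steps. All paths and circuits are self-avoiding.

Suppose that each site is declared good or bad. We use the following standard forms of planar duality.
\begin{itemize}
\item[(D1)] If no good path joins $x\in\Lambda_n$ to a neighbour of $\partial\Lambda_n$ inside $\Lambda_n$, then $x$ is bad or is surrounded by a bad $*$-circuit in $\Lambda_n$.
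\item[(D2)] An annulus $\Lambda_\ell\setminus\Lambda_n$ contains a good circuit around $\Lambda_n$ or is crossed by a bad $*$-path. Likewise, it is crossed by a good path or contains a bad $*$-circuit around $\Lambda_n$.
\end{itemize}
If every finite set $U$ is entirely bad with probability at most $\varepsilon^{|U|}$, where $\varepsilon\le10^{-3}$, then the event in (D1) has probability at most
\begin{equation}
\label{peierls}
\varepsilon+\sum_{k\ge4}k(8\varepsilon)^k\le2\varepsilon.
\end{equation}

\subsection{Gibbs specifications and weak spatial mixing}

Let $\const$ have a safe symbol and let $\beta\in(0,\infty]$. Put $w(u,v)=1$ if $u$ and $v$ are adjacent in $\const$, and $w(u,v)=e^{-\beta}$ otherwise. For a finite set $A$ and any $\omega\in\cV^{\partial A}$, define a probability measure on $\cV^A$ by
\begin{equation}
\label{spec}
\pi_A^\omega(\alpha)=\frac1{Z_A^\omega}\prod_{\{x,y\}\in E_A}w\big((\alpha\omega)(x),(\alpha\omega)(y)\big),
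\end{equation}
where $\alpha\omega$ is the concatenation. The safe symbol ensures that $Z_A^\omega>0$. We call $\pi$ the \emph{$(\const,\beta)$-specification}.

For $\beta=\infty$, this is the uniform specification on $\Hom(\Z^2,\const)$. For $\beta<\infty$, it is an isotropic nearest-neighbour specification without hard constraints, at inverse temperature $\beta$. Both are Gibbs specifications in the sense of \cite{BP}. A \emph{Gibbs measure} is a probability measure whose conditional law on each finite $A$, given the outside, is \eqref{spec}. There is a \emph{phase transition} if there is more than one Gibbs measure.

\begin{definition}
A specification $\pi$ has \emph{WSM} if there is a function $f(n)\searrow0$ such that
\[
\left|\pi_A^{\omega_1}(\mathcal{E})-\pi_A^{\omega_2}(\mathcal{E})\right|\le|B|\,f(\dist(B,\partial A))
\]
for all finite sets $B\subseteq A$, all events $\mathcal{E}$ determined by $B$, and all $\omega_1,\omega_2$. It has \emph{exponential WSM} if we can take $f(n)=Ce^{-cn}$ with $c>0$.
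\end{definition}

In \cite{BP} the bound is only required for cylinder events and globally admissible boundary conditions. Both versions imply uniqueness of the Gibbs measure, so our results hold for both.

\subsection{Solution groups}

A \emph{linear system} $S$ is a finite list of equations
\[
\sum_{j\in X_i}z_j=b_i\qquad(1\le i\le s)
\]
over $\F_2$. We assume that every $X_i$ is nonempty and that every variable occurs in some equation.

\begin{definition}[\cite{CLS}]
The \emph{solution group} $\Gamma(S)$ has a generator $g_j$ for each variable and one further generator $J$. Its relations are $g_j^2=J^2=[J,g_j]=1$ for all $j$ and, for every $i$,
\[
[g_j,g_k]=1\quad(j,k\in X_i),\qquad\prod_{j\in X_i}g_j=J^{b_i}.
\]
\end{definition}

\begin{theorem}[\cite{Slofstra}]
\label{slofstra}
No algorithm decides, given a linear system $S$, whether $J=1$ in $\Gamma(S)$.
\end{theorem}

\section{Homomorphisms from planar graphs}
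\label{planar}

Fix a linear system $S$. We define two graphs $\cD^+$ and $\cD^-$. The vertices of $\cD^-$ are the pairs $(i,a)$ with $a\in\F_2^{X_i}$ and $\sum_ja_j=b_i$. The vertices of $\cD^+$ are the pairs $(i,a)$ with $a\in\F_2^{X_i}$ and $\sum_ja_j=0$. In each graph, $(i,a)$ is adjacent to $(i',a')$ if $a$ and $a'$ agree on $X_i\cap X_{i'}$. Thus every vertex has a loop, and both graphs have $q:=\sum_i2^{|X_i|-1}$ vertices.

These are the complements of the graphs in \cite{AMR}. The next proposition is essentially contained in \cite{AMR,CLS,MR}. We give a direct proof, using planar diagrams as in \cite{Arkhipov,Slofstra}.

\begin{proposition}
\label{counts}
Let $K$ be a finite simple graph.
\begin{enumerate}
\item $\hom(K,\cD^-)\le\hom(K,\cD^+)$.
\item If $J\ne1$ and $K$ is planar, then equality holds.
\item If $J=1$, then $\hom(Q_N,\cD^-)<\hom(Q_N,\cD^+)$ for some $N$.
\end{enumerate}
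\end{proposition}

\begin{proof}
Give each vertex $x$ of $K$ a \emph{type} $\tau(x)\in\{1,\dots,s\}$. The homomorphisms to $\cD^-$ with first coordinates $\tau$ are the solutions of the following system $L(K,\tau)$:
\begin{align*}
\sum_{j\in X_{\tau(x)}}z_{x,j}&=b_{\tau(x)}&&\text{for each vertex }x,\\
z_{x,j}+z_{y,j}&=0&&\text{for each edge $\{x,y\}$ and each }j\in X_{\tau(x)}\cap X_{\tau(y)}.
\end{align*}
The homomorphisms to $\cD^+$ with first coordinates $\tau$ are the solutions of the associated homogeneous system. This proves (1), and shows that equality holds if and only if $L(K,\tau)$ is solvable for every $\tau$.

For (2), let $K$ be a plane graph and suppose that some $L(K,\tau)$ is unsolvable. Then some set of its equations sums to $0=1$. Let $U$ be the set of vertices whose equations belong to this set, so that $\sum_{x\in U}b_{\tau(x)}=1$. For each edge equation $z_{x,j}+z_{y,j}=0$ in the set, draw an edge from $x$ to $y$ with label $g_j$. This gives a plane multigraph.

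At a vertex $x$, each label $g_j$ with $j\in X_{\tau(x)}$ occurs an odd number of times if $x\in U$, and an even number of times otherwise. So the clockwise product of the labels around $x$ is $J^{b_{\tau(x)}}$ in the first case and $1$ in the second. In particular it is central, and does not depend on where we start reading. The product of these elements over all vertices is $J$.

Now contract a non-loop edge with label $g$. If the words at its ends are $Wg$ and $gW'$, then the word at the new vertex is $WW'$, whose value is the product of the two old values. After all possible contractions, each component is a single vertex with non-crossing loops. Its word reduces to the empty word by cancelling adjacent equal letters. Hence $J=1$, which proves (2).

For (3), suppose that $J=1$. By van Kampen's lemma \cite[Chapter V]{LS}, there is a finite connected plane multigraph, with edges labelled by generators, in which every bounded face reads a defining relator and the outer face reads the one-letter word $J$. Let $K$ be the simple planar graph whose vertices are the bounded faces, two distinct faces being adjacent if they share an edge. Give each face $f$ a type $\tau(f)$ such that every $g_j$ in its relator has $j\in X_{\tau(f)}$. For the relator of the $i$th equation, we choose type $i$.

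Suppose that $z$ solves $L(K,\tau)$. To each side of an edge that lies in a bounded face $f$, assign the value $z_{f,j}$ if the label is $g_j$, and the value $1$ if the label is $J$. The values around each bounded face sum to $0$. On the other hand, the two sides of an edge have equal values, except for the single edge on the outer face, which contributes $1$. This is a contradiction, so $L(K,\tau)$ is unsolvable.

Every planar graph is a minor of a grid \cite{RST}, so $K$ is a minor of some $Q_N$. Give type $\tau(f)$ to all sites in the connected branch set of $f$, and give arbitrary types to the remaining sites. Adjacent sites of equal type must carry equal vectors, so a solution of the resulting system on $Q_N$ would solve $L(K,\tau)$. Hence there is none, which proves (3).
\end{proof}

\section{A constraint graph with two competing phases}
\label{model}

\subsection{The construction}

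\begin{definition}
Given $m\ge1$, let $\const^\pm$ be obtained from $\cD^\pm$ by adding a set $\cP^\pm$ of $m$ \emph{plain} vertices, each adjacent to every vertex of $\const^\pm$, itself included. Let $\const(S,m)$ be the disjoint union of $\const^+$ and $\const^-$, together with a safe symbol $0$.
\end{definition}

\begin{theorem}
\label{main}
Let $S$ be a linear system, $m\ge2^{40}q^2$, $\const=\const(S,m)$ and $\beta\in[\log(m+1),\infty]$.
\begin{enumerate}
\item If $J\ne1$ in $\Gamma(S)$, then the $(\const,\beta)$-specification has at least two translation-invariant Gibbs measures.
\item If $J=1$ in $\Gamma(S)$, then the $(\const,\beta)$-specification has exponential WSM.
\end{enumerate}
\end{theorem}

\begin{example}
Let $S$ be the Mermin--Peres magic square: nine variables in a $3\times3$ array, with row sums $0,0,0$ and column sums $0,0,1$. This system has no solution. Hence $L(K,\tau)$ is unsolvable when $K$ is the complete graph with one vertex of each type, and \eqref{expand} below shows that $\const^+$ and $\const^-$ are not isomorphic. However, the usual representation by Pauli matrices sends $J$ to $-I$, so $J\ne1$. The two phases therefore coexist at all low temperatures, although no automorphism of $\const$ exchanges them.
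\end{example}

Until the end of Section \ref{weak}, we fix $S$, $m$ and $\beta$ as in Theorem \ref{main}. Put $\varepsilon=(2^{11}+q)/m$. Then
\begin{equation}
\label{constants}
|\cV|\le m^2,\qquad\varepsilon\le2^{-28},\qquad16\varepsilon\sqrt m\le\tfrac12.
\end{equation}
A site is called \emph{occupied} if its symbol is not $0$. An occupied site is \emph{positive} or \emph{negative} according to whether its symbol lies in $\const^+$ or $\const^-$, and it is \emph{decorated} if its symbol lies in $\cD^+$ or $\cD^-$.

For a finite subgraph $K$ of $\Z^2$, define
\[
\rho(K)=\frac{\hom(K,\const^-)}{\hom(K,\const^+)}.
\]

\begin{lemma}
\label{ratio}
We always have $\rho(K)\le1$. If $J\ne1$, then $\rho(K)=1$. If $J=1$, then there are $N$ and $\gamma\in(0,1)$ such that $\rho(K)\le\gamma^k$ whenever $K$ contains $k$ disjoint translates of $Q_{N+2}$.
\end{lemma}

\begin{proof}
Sorting homomorphisms by their set $U$ of decorated sites gives
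\begin{equation}
\label{expand}
\hom(K,\const^\pm)=\sum_Um^{|K|-|U|}\hom(K[U],\cD^\pm).
\end{equation}
The first two claims follow from Proposition \ref{counts}.

Suppose that $J=1$, and take $N$ with $\theta:=\hom(Q_N,\cD^-)/\hom(Q_N,\cD^+)<1$. Let $U$ be the decorated set of a uniformly random homomorphism from $K$ to $\const^+$. By \eqref{expand},
\[
\rho(K)=\Ex\left[\frac{\hom(K[U],\cD^-)}{\hom(K[U],\cD^+)}\right].
\]
The fraction is a product over the components of $K[U]$, and every factor is at most $1$. Call one of the $k$ squares \emph{marked} if $U$ meets it exactly in its inner $N\times N$ square. A marked square gives a component $Q_N$, and so a factor $\theta$.

Any values outside a square have an extension that marks it: use plain symbols on its border and one looped vertex of $\cD^+$ inside. So each square is marked with conditional probability at least $p:=(m+q)^{-(N+2)^2}$, given all values outside it. Therefore $\rho(K)\le(1-p(1-\theta))^k$.
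\end{proof}

\subsection{A cluster representation}

We use a variant of the random-cluster representation of the Widom--Rowlinson model (see \cite{GHM}). Put $t=1/(e^\beta-1)\in[0,1/m]$, so that $w(u,v)$ is proportional to $\mathbf{1}_{\{u\sim v\}}+t$.

Let $\Lambda$ be a box and let $\omega\in\cV^{\partial\Lambda}$. Consider a configuration $\alpha\in\cV^\Lambda$ and a set $F\subseteq E_\Lambda$ of \emph{broken} edges. The pair $(\alpha,F)$ is \emph{admissible} if $\alpha\omega$ maps every unbroken edge of $E_\Lambda$ to an edge of $\const$. Let $\Prob_\Lambda^\omega$ give each admissible pair probability proportional to $t^{|F|}$, with $0^0=1$. Its $\alpha$-marginal is $\pi_\Lambda^\omega$.

The \emph{skeleton} of $(\alpha,F)$ is $\xi=(O,F)$, where $O$ is the set of occupied sites of $\Lambda$. Its \emph{clusters} are the components of the graph formed by the occupied sites of $\Lambda\cup\partial\Lambda$ and the unbroken edges of $E_\Lambda$ between them. All sites in a cluster have the same sign. A cluster is \emph{free} if it does not meet $\partial\Lambda$.

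Suppose that $\omega$ has no negative site. Then the probability of $\xi$ is proportional to
\begin{equation}
\label{skeleton}
W(\xi)=t^{|F|}M(\xi)\prod_{K\text{ free}}(1+\rho(K)),
\end{equation}
where $M(\xi)$ is the number of admissible pairs with skeleton $\xi$ and no negative site. Given $\xi$, the signs of the free clusters are independent, and $K$ is negative with probability $\rho(K)/(1+\rho(K))$.

Assign each edge of $E_\Lambda$ to one of its ends in $\Lambda$, called its \emph{owner}. A site of $\Lambda$ is \emph{open} if it is occupied and owns no broken edge, and \emph{closed} otherwise. It is \emph{defective} if it is closed or decorated. An open site lies in the same cluster as each of its open neighbours, and as each of its occupied neighbours in $\partial\Lambda$.

\begin{lemma}
\label{defects}
Suppose that $\omega$ has no negative site. Under $\Prob_\Lambda^\omega$, the open sites stochastically dominate Bernoulli site percolation with density $1-\varepsilon$. Moreover, any $U\subseteq\Lambda$ is entirely defective with probability at most $\varepsilon^{|U|}$.
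\end{lemma}

\begin{proof}
Let $x$ be closed in $\xi$. Obtain $\xi'$ from $\xi$ by making $x$ occupied and restoring the edges that it owns. In a configuration with no negative site, any symbol of $\cP^+$ can be placed at $x$. If $x\notin O$, this gives $M(\xi')\ge mM(\xi)$. If $x\in O$, it gives
\[
M(\xi')\ge\frac m{m+q}M(\xi)\ge\frac12M(\xi),
\]
and in this case at least one factor $t\le1/m$ disappears from \eqref{skeleton}. At most five clusters of $\xi$ are affected, and each factor $1+\rho(K)$ lies in $[1,2]$. So in both cases $W(\xi)\le(2^6/m)W(\xi')$.

The site $x$ and the edges that it owns have at most $2^5$ joint states. Hence $x$ is closed with conditional probability at most $2^{11}/m$, given the rest of the skeleton. This proves the first claim.

Now condition on the skeleton, on all signs, and on the symbols away from $x$. If $x$ is occupied, then its symbol is uniform on a set consisting of $m$ plain symbols and at most $q$ others. So $x$ is decorated with conditional probability at most $q/m$. It follows that $U$ is entirely defective with probability at most
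\[
\sum_{U'\subseteq U}(2^{11}/m)^{|U'|}(q/m)^{|U\setminus U'|}=\varepsilon^{|U|}.\qedhere
\]
\end{proof}

The safe symbol lets us change the boundary condition at a controlled cost.

\begin{lemma}
\label{compare}
Suppose that $\omega,\omega'\in\cV^{\partial\Lambda_n}$ differ at no more than $k$ sites, and that the event $\mathcal{E}$ is determined by $\Lambda_{n-1}$. Then $\pi_{\Lambda_n}^\omega(\mathcal{E})\le m^{4k}\,\pi_{\Lambda_n}^{\omega'}(\mathcal{E})$.
\end{lemma}

\begin{proof}
At most $k$ sites of $\Lambda_n$ are adjacent to a disagreement. Writing $0$ at these sites preserves $\mathcal{E}$, does not decrease the weight in \eqref{spec}, and makes that weight the same for $\omega$ and $\omega'$. This map is at most $|\cV|^k$-to-one. So the total weight of $\mathcal{E}$ under $\omega$ is at most $|\cV|^k$ times its total weight under $\omega'$. In the same way, $Z_{\Lambda_n}^{\omega'}\le|\cV|^kZ_{\Lambda_n}^\omega$. Now use \eqref{constants}.
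\end{proof}

\section{The case of a phase transition}
\label{coexist}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $\omega^\pm$ be a constant boundary condition with value in $\cP^\pm$. Under $\omega^+$, a site joined by an open path to a neighbour of $\partial\Lambda_n$ is positive. By Lemma \ref{defects} and \eqref{peierls},
\begin{equation}
\label{plus}
\pi_{\Lambda_n}^{\omega^+}(x\text{ is positive})\ge1-2\varepsilon\qquad\text{for all }x\in\Lambda_n.
\end{equation}

A plain boundary symbol constrains only the sign of its cluster. So, under either boundary condition, the number of configurations with a given skeleton and a given permitted choice of signs is a product of factors $\hom(K,\const^\pm)$, where the graphs $K$ are subgraphs of $\Z^2$. Since $J\ne1$, Lemma \ref{ratio} shows that this number does not depend on the signs. Hence the law of the signs under $\omega^-$ is obtained from their law under $\omega^+$ by reversing them all, and
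\begin{equation}
\label{minus}
\pi_{\Lambda_n}^{\omega^-}(x\text{ is negative})\ge1-2\varepsilon\qquad\text{for all }x\in\Lambda_n.
\end{equation}

Take subsequential limits as $n\to\infty$, and then subsequential limits of averages over translations. We obtain two translation-invariant Gibbs measures, which are distinct by \eqref{plus} and \eqref{minus}.
\end{proof}

\section{The case of weak spatial mixing}
\label{weak}

In this section $J=1$, and $N$ and $\gamma$ are as in Lemma \ref{ratio}. Constants may depend on $S$ and $m$, but not on boundary conditions. It is essential that $m$ has already been fixed in terms of $q$ alone, since there is no computable bound on $N$.

We first show that the positive phase fills most of a large box.

\begin{lemma}
\label{volume}
There is $c>0$ such that, for all large $n$ and all $\omega$,
\[
\pi_{\Lambda_n}^\omega\big(\text{more than $|\Lambda_n|/1200$ sites of $\Lambda_{n-1}$ are not positive}\big)\le e^{-cn^2}.
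\]
\end{lemma}

\begin{proof}
By Lemma \ref{compare}, changing the whole boundary condition costs a factor $e^{O(n)}$. So we may assume that $\omega\equiv0$, and then all clusters are free. Put $\delta=1/6000$ and choose $k$ with $\gamma^{k\delta}\le1/4$.

Tile $\Z^2$ by $L\times L$ blocks. A \emph{witness} for a block is a connected set of open sites, lying within distance $R$ of the block, that contains at least $(1-\delta)L^2$ sites of the block and $k$ disjoint $(N+2)\times(N+2)$ squares inside the block.

We choose $L$ and $R$ so that, in Bernoulli percolation with density $1-\varepsilon$, a block has a witness with probability greater than $1-\delta$. To see that this is possible, recall that the infinite cluster is unique. It has density at least $1-2\varepsilon>1-\delta$ by \eqref{peierls}, and it contains any given square with positive probability. By the ergodic theorem, for large $L$ it contains the required sites and squares with probability greater than $1-\delta/2$. For this $L$, the probability that its sites in the block are not all connected within distance $R$ of the block tends to $0$ as $R\to\infty$.

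Consider the blocks whose $R$-neighbourhoods lie in $\Lambda_n$, and let $T$ be their number. They cover all but $O(n)$ sites of $\Lambda_n$. In Bernoulli percolation, the events that these blocks have witnesses are increasing, and they split into a bounded number of independent families. By Hoeffding's inequality and Lemma \ref{defects}, outside an event of probability $e^{-c'n^2}$, at most $2\delta T$ blocks have no witness.

Condition on the skeleton and choose a witness for each block that has one. Every witness lies in a single cluster. The clusters containing any given $j$ witnesses contain, between them, $kj$ disjoint translates of $Q_{N+2}$. By Lemma \ref{ratio} and the independence of signs, they are all negative with probability at most $\gamma^{kj}$. So the probability that at least $\delta T$ witnesses are negative is at most $2^T\gamma^{k\delta T}\le2^{-T}$.

Outside these two exceptional events, the number of sites that are not positive is at most $4\delta|\Lambda_n|+O(n)$. For large $n$ this is at most $5\delta|\Lambda_n|=|\Lambda_n|/1200$.
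\end{proof}

Lemma \ref{volume} still allows thin negative regions to reach the centre of the box. We exclude them by passing to a smaller box whose boundary is almost entirely positive.

\begin{lemma}
\label{circuit}Let $\alpha_1,\alpha_2$ be independent, with laws $\pi_{\Lambda_{4n}}^{\omega_1}$ and $\pi_{\Lambda_{4n}}^{\omega_2}$. Let $\mathcal{N}$ be the event that $\Lambda_{2n}\setminus\Lambda_n$ contains no circuit around $\Lambda_n$ on which both $\alpha_1$ and $\alpha_2$ take values in $\cP^+$. There are $C,c>0$ such that $\Prob(\mathcal{N})\le Ce^{-cn}$ for all $n$, $\omega_1$ and $\omega_2$.
\end{lemma}

\begin{proof}
We may assume that $n$ is large. The $n-1$ sets $\partial\Lambda_\ell$ with $3n\le\ell\le4n-2$ are disjoint and lie in $\Lambda_{4n-1}$. By Lemma \ref{volume}, outside an event of probability $2e^{-cn^2}$, there are $\ell_1,\ell_2$ in this range such that $\alpha_i$ has at most
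\[
\frac{(8n+1)^2}{1200(n-1)}\le\frac n{16}
\]
non-positive sites on $\partial\Lambda_{\ell_i}$.

Fix a pair $(\ell_1,\ell_2)$, and condition on values of $\alpha_i$ outside $\Lambda_{\ell_i}$ that have this property, for $i=1,2$. Replace each non-positive boundary symbol by a symbol of $\cP^+$, and call the new boundary conditions $\omega_1',\omega_2'$. Applying Lemma \ref{compare} in each coordinate, we see that the conditional probability of $\mathcal{N}$ is at most $m^{n/2}\,\Prob'(\mathcal{N})$, where
\[
\Prob'=\Prob_{\Lambda_{\ell_1}}^{\omega_1'}\otimes\Prob_{\Lambda_{\ell_2}}^{\omega_2'}.
\]

Under $\Prob'$, call a site \emph{bad} if it is defective in at least one of the two copies. We claim that $\mathcal{N}$ implies the existence of a bad $*$-path with $n$ sites in $\Lambda_{4n}$. Suppose there is none. By (D2), $\Lambda_{2n}\setminus\Lambda_n$ contains a circuit around $\Lambda_n$ with no bad site. In each copy, this circuit is open and carries only plain symbols.

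A $*$-circuit around $\Lambda_n$ has more than $n$ sites, so neither copy has a closed one. By (D2) again, in copy $i$ an open path crosses $\Lambda_{\ell_i}\setminus\Lambda_n$. This path meets our circuit and joins it to the boundary, which is positive. So the circuit takes values in $\cP^+$ in both copies, which proves the claim.

By Lemma \ref{defects}, any $n$ given sites are all bad with probability at most $(2\varepsilon)^n$. Thus $\Prob'(\mathcal{N})\le|\Lambda_{4n}|(16\varepsilon)^n$. Summing over $(\ell_1,\ell_2)$ and using \eqref{constants}, we obtain
\[
\Prob(\mathcal{N})\le2e^{-cn^2}+n^2|\Lambda_{4n}|\,2^{-n}.\qedhere
\]
\end{proof}

We conclude with the exchange argument of van den Berg \cite{vdB}.

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $B\subseteq A$ be finite, and let $\alpha_1,\alpha_2$ be independent with laws $\pi_A^{\omega_1}$ and $\pi_A^{\omega_2}$. Put $n=\lfloor(\dist(B,\partial A)-1)/8\rfloor$. We may assume that $n\ge1$. Then $x+\Lambda_{4n}\subseteq A$ for all $x\in B$. Define
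\[
Y=\{y\in A:\alpha_1(y)\in\cP^+\text{ and }\alpha_2(y)\in\cP^+\}.
\]
Let $\mathcal{C}$ be the event that every $x\in B$ is surrounded by a circuit in $Y\cap(x+\Lambda_{2n})$. Conditioning outside each box $x+\Lambda_{4n}$ and applying Lemma \ref{circuit} gives $\Prob(\mathcal{C}^c)\le|B|Ce^{-cn}$.

On $\mathcal{C}$, let $I$ be the union of the components of $\Z^2\setminus Y$ that meet $B$. Then $I\subseteq A$, $\partial I\subseteq Y$ and $B\subseteq I\cup Y$. Exchange $\alpha_1$ and $\alpha_2$ on $I\cup Y$. This does not change $Y$, so it is an involution of $\mathcal{C}$. Every edge leaving $I\cup Y$ does so from a site of $Y$, and all vertices of $\cP^+$ have the same neighbours in $\const$. So the involution preserves the product of the two weights. It also exchanges $\alpha_1|_B$ and $\alpha_2|_B$. Hence, for every event $\mathcal{E}$ determined by $B$,
\[
\left|\pi_A^{\omega_1}(\mathcal{E})-\pi_A^{\omega_2}(\mathcal{E})\right|\le\Prob(\mathcal{C}^c)\le|B|Ce^{-cn}.\qedhere
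\]
\end{proof}

\begin{remark}
For $\beta<\infty$, the theorem of Martinelli, Olivieri and Schonmann \cite{MOS} upgrades exponential WSM on $\Z^2$ to exponential SSM for square volumes. We do not claim that these models have SSM for volumes of arbitrary shape, which is the notion used in \cite{BP,DS}. The next section treats that notion by another method.
\end{remark}

\section{Strong spatial mixing}
\label{strong}

\subsection{Positive interactions}

A \emph{positive interaction} consists of a finite alphabet $\mathcal{A}$, a finite set $R\subseteq\Z^2$ and a function $w:\mathcal{A}^R\to\mathbb{Q}_{>0}$. For a finite set $A$ and $\omega\in\mathcal{A}^{\Z^2\setminus A}$, the probability $\pi_A^\omega(\alpha)$ is proportional to the product of the values of $w$ on $\alpha\omega$, over all translates of $R$ that meet $A$.

\begin{definition}
The interaction has \emph{exponential SSM} if there are $C,c>0$ such that
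\[
\left|\pi_A^{\omega_1}(\alpha)-\pi_A^{\omega_2}(\alpha)\right|\le C|B|e^{-c\,\dist(B,\Sigma)}
\]
for all finite sets $B\subseteq A$, all $\alpha\in\mathcal{A}^B$ and all $\omega_1,\omega_2$. Here $\Sigma$ is the set of sites where $\omega_1$ and $\omega_2$ differ.
\end{definition}

As in \cite{BP}, it suffices to check this for singletons $B$. Indeed, one can reveal the sites of $B$ one at a time, removing each from $A$.

\begin{theorem}
\label{ssm}
From a nonempty finite set $\mathcal{T}$ of Wang tiles, one can compute a positive interaction that has exponential SSM if and only if $\mathcal{T}$ does not tile the plane.
\end{theorem}

The boundary condition will supply the tiling. A valid tiling will make an Ising model exactly critical, and every error will weaken a bond.

\subsection{The Ising model with weakened bonds}

We write the Ising weight as $\prod_{b=\{x,y\}}(1+\kappa_b\sigma_x\sigma_y)$, with \emph{strengths} $\kappa_b\in[0,1)$. We denote by $\langle\sigma_0\rangle_n^+$ the magnetization at the origin in $\Lambda_n$, with plus boundary condition and no external field. We use the following known facts.
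\begin{itemize}
\item[(I1)] The model on $\Z^2$ with horizontal strength $\kappa_1=1/2$ and vertical strength $\kappa_2=1/3$ is critical, since $\kappa_1+\kappa_2+\kappa_1\kappa_2=1$ (see \cite{CDC}). For this model, $\langle\sigma_0\rangle_n^+$ does not decay exponentially. It does decay exponentially if both strengths are strictly decreased \cite{ABF,DCT}.
\item[(I2)] (Ding, Song and Sun \cite{DSS}.) Consider a ferromagnetic Ising model on a finite graph. Let $g$ and $h$ be external fields with values in $[-\infty,\infty]$ and $[0,\infty]$ respectively, never both infinite at the same site. Then, for every site $x$,
\[
\langle\sigma_x\rangle_{g+h}-\langle\sigma_x\rangle_{g-h}\le\langle\sigma_x\rangle_h-\langle\sigma_x\rangle_{-h}.
\]
\end{itemize}

The next lemma is a strict inequality of the kind proved in \cite{AG,BGK}. We need it for non-periodic sets of bonds, so we include a proof.

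\begin{lemma}
\label{ising}
For each $N\ge2$ there are $C,c>0$ with the following property. Suppose that $\kappa_b\le\kappa_i$ for every bond $b$ in direction $i$, and that every $N\times N$ square contains a bond with at most half of this critical strength. Then $\langle\sigma_0\rangle_{2n}^+\le Ce^{-cn}$ for all $n$.
\end{lemma}

\begin{proof}
We may assume that $n$ is large. Let $\phi$ be the wired random-cluster measure on configurations $\zeta\in\{0,1\}^{E_{\Lambda_{2n}}}$, with cluster weight $2$ and with weight $e^{y_b}=2\kappa_b/(1-\kappa_b)$ for each open bond $b$. Then $\langle\sigma_0\rangle_{2n}^+=\phi(X)$, where $X$ is the indicator that $0$ is connected to the boundary. We use the FKG inequality and monotonicity in the weights and boundary conditions (see \cite{Grimmett}). Note that $\partial\phi(X)/\partial y_b=\Cov(X,\zeta_b)\ge0$.

Let $y^c$ denote the critical weights. Tile $\Z^2$ by $N\times N$ squares, and let $F$ consist of one weakened bond from each. By monotonicity, we may assume that $y=y^c-(\log2)\mathbf{1}_F$. For $\delta\in(0,1]$ to be chosen, interpolate by
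\[
y(\lambda)=y^c-\lambda(\log2)\mathbf{1}_F-(1-\lambda)\delta\,\mathbf{1}_{E_{\Lambda_n}},\qquad0\le\lambda\le1.
\]
Let $e\in E_{\Lambda_n}$, and let $f\in F$ belong to a square containing an end of $e$. We claim that
\begin{equation}
\label{cov}
\Cov(X,\zeta_f)\ge c_1\Cov(X,\zeta_e),
\end{equation}
where $c_1\in(0,1]$ depends only on $N$.

To prove this, assume that $e\ne f$. Choose a cycle of length $O(N)$ through $e$ and $f$, and let $\Delta$ be the set of bonds that meet this cycle. Condition on the bonds outside $\Delta$. With conditional probability bounded below in terms of $N$, the open bonds of $\Delta\setminus\{e,f\}$ are exactly those on the cycle. In that case $e$ and $f$ join the same two otherwise isolated clusters. Their joint states $00,10,01,11$ then have weights $4$, $2e^{y_e}$, $2e^{y_f}$, $2e^{y_e+y_f}$, so their covariance is bounded below. All other terms in the law of total covariance are nonnegative by FKG. Hence
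\[
\Cov(\zeta_e,\zeta_f\mid\zeta|_{\Delta^c})\ge c_1.
\]
It follows that the increasing function $u=\phi(\zeta_f\mid\zeta_e,\zeta|_{\Delta^c})$ increases by at least $c_1$ when $e$ is opened. Thus $u-c_1\zeta_e$ is increasing. Applying FKG first conditionally and then unconditionally, we get
\[
\Cov(X,\zeta_f)\ge\Cov(X,u)\ge c_1\Cov(X,\zeta_e),
\]
which is \eqref{cov}.

Each $f$ serves at most $4N^2$ bonds $e$. So if $\delta=c_1(\log2)/(4N^2)$, then $\phi(X)$ is nonincreasing in $\lambda$. At $\lambda=0$ it is at most the magnetization $\langle\sigma_0\rangle_n^+$ of the model with weights $y^c-\delta$, which decays exponentially by (I1).
\end{proof}

\subsection{The reduction}

\begin{proof}[Proof of Theorem \ref{ssm}]
The symbol at a site $x$ consists of a spin $\sigma_x\in\{\pm1\}$, a tile $\tau_x\in\mathcal{T}$, and four \emph{masks} $\nu_x^v\in\{\pm1\}$, indexed by $v\in\{\pm e_1,\pm e_2\}$. A \emph{bond} is a pair $b=\{x,x+2e_i\}$, so the bonds form four disjoint copies of the square lattice. The \emph{controls} of $b$ are the sites $x'=x+(1,1)$ and $x''=x'+2e_i$.

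Put $\chi_b=1$ if the tile $\tau_{x''}$ may be placed next to $\tau_{x'}$ in direction $e_i$, and $\chi_b=0$ otherwise. The bond $b$ contributes the factor
\[
1+\frac{\kappa_i}2\left(1+\chi_b\,\nu_{x'}^{e_i}\,\nu_{x''}^{-e_i}\right)\sigma_x\sigma_{x+2e_i}.
\]
These factors define a positive interaction. Each involves only sites at mutual distance at most $4$, and each mask occurs in exactly one of them.

Fix $A$ and $\omega$, and average over the masks in $A$. The factor of every bond with a control in $A$ becomes $1+(\kappa_i/2)\sigma_x\sigma_{x+2e_i}$, which no longer involves the tiles. This has two consequences.
\begin{itemize}
\item[(a)] Under $\pi_A^\omega$, the spins form a ferromagnetic Ising model with strengths $\kappa_b\in\{0,\kappa_i/2,\kappa_i\}$, in which the spins outside $A$ are fixed. We have $\kappa_b=\kappa_i$ only if both controls of $b$ lie outside $A$ and carry matching tiles.
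\item[(b)] Given the spins, the tiles in $A$ are independent and uniform. Given the spins and tiles, the masks of different bonds are independent. So the conditional law of the symbol at $x$, given all spins, depends only on the spins and on $\omega$ within distance $4$ of $x$.
\end{itemize}
We use the same rule to define $\kappa_b$ for bonds with no end in $A$.

Suppose that $\mathcal{T}$ tiles the plane. Take $A=\{2x:x\in\Lambda_n\}$. Let $\omega^+$ and $\omega^-$ carry the same valid tiling on $(1,1)+2\Z^2$, with all masks equal to $1$. Let their spins on $2\Z^2\setminus A$ be $+1$ and $-1$ respectively, and let them agree in all other respects. Then the spins in $A$ form a critical Ising model. The two probabilities of the event $\{\sigma_0=1\}$ differ by $\langle\sigma_0\rangle_n^+$, while all disagreements are at distance greater than $2n$ from $0$. By (I1), exponential SSM fails.

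Now suppose that $\mathcal{T}$ does not tile the plane. By compactness, it does not tile an $N\times N$ square for some $N\ge2$. By (a), for every $A$ and $\omega$, the strengths on each of the four sublattices satisfy the hypotheses of Lemma \ref{ising}.

Let $x\in A$, and let $\omega_1$ and $\omega_2$ agree within a large distance $d$ of $x$. On the box $x+\Lambda_{\lfloor d/3\rfloor}$, the two Ising models in (a) have the same strengths and the same fixed spins. Keeping these fixed spins, let $\langle\cdot\rangle^+$ and $\langle\cdot\rangle^-$ be the Ising measures on this box with plus and minus boundary conditions. Both spin laws lie between these two measures in stochastic order. So the total variation distance between their marginals on the ball of radius $4$ around $x$ is at most
\[
\sum_{y:\,\dist(x,y)\le4}\left(\langle\sigma_y\rangle^+-\langle\sigma_y\rangle^-\right).
\]

Apply (I2), with $g$ representing the fixed spins and $h$ the boundary of the box. Each term of the sum is then at most twice the magnetization at $y$ in the same box, with plus boundary condition and no fixed spins. By monotonicity in the volume and Lemma \ref{ising}, this is at most $Ce^{-cd}$, where $C,c>0$ depend only on $N$. By (b), a bound of the same form holds for the law of the entire symbol at $x$. This proves exponential SSM.
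\end{proof}

\section{Summary of consequences}
\label{summary}

\begin{theorem}
\label{undecidable}
Each of the following problems is undecidable.
\begin{enumerate}
\item Given a graph $\const$ with a safe symbol, decide whether the uniform specification on $\Hom(\Z^2,\const)$ has a unique Gibbs measure. The same holds with uniqueness replaced by WSM or by exponential WSM.
\item The same three problems for the $(\const,\beta)$-specification at positive temperature, given $\const$ and the integer $e^\beta$.
\item Given a graph $\const$ with a safe symbol, decide whether the $(\const,\beta)$-specification has a phase transition for all sufficiently large finite $\beta$.
\item Given a graph $\const$ with a safe symbol, decide whether $\Hom(\Z^2,\const)$ has a unique measure of maximal entropy.
\item Given two graphs with safe symbols, decide whether their homomorphism spaces on $\Z^2$ have the same topological entropy.
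\item Given a positive interaction on $\Z^2$, decide whether it has exponential SSM.
\end{enumerate}
\end{theorem}

\begin{proof}
Given $S$, we can compute $m=2^{40}q^2$ and $\const(S,m)$. So (1), (2) and (3) follow from Theorems \ref{slofstra} and \ref{main}, taking $e^\beta=m+1$ for (2).

A space with a safe symbol is a strongly irreducible shift of finite type. Its measures of maximal entropy are therefore exactly the translation-invariant Gibbs measures of the uniform specification \cite{BS}. This gives (4).

The graphs $\const^\pm$ have safe symbols, and the entropies of their homomorphism spaces are $\lim_nn^{-2}\log\hom(Q_n,\const^\pm)$. By Lemma \ref{ratio}, these are equal if and only if $J\ne1$. This gives (5).

Finally, (6) follows from Theorem \ref{ssm} and Berger's theorem \cite{Berger} that it is undecidable whether a set of Wang tiles tiles the plane.
\end{proof}

\begin{corollary}
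There is no computable function $n(k)$ with the following property. Whenever $\const$ has $k$ vertices and a safe symbol, and its uniform specification has exponential WSM, any two boundary conditions on $\Lambda_{n(k)}$ give laws at the origin within total variation distance $1/2$.
\end{corollary}

\begin{proof}
These total variation distances are rational numbers that can be computed exactly. For $\const=\const(S,m)$ with $J\ne1$, the inequalities \eqref{plus} and \eqref{minus} give two boundary conditions for which the distance is at least $1-4\varepsilon>1/2$, in every box. So such a function would allow us to decide whether $J=1$.
\end{proof}

\begin{remark}
These results have three limitations. First, Theorem \ref{main} uses planarity, and we do not prove its analogue for $\Hom(\Z^d,\const)$ with $d\ge3$. Second, the interactions in Theorem \ref{ssm} have a fixed finite range but are not isotropic nearest-neighbour interactions. We do not know whether SSM for arbitrary shapes is decidable in that smaller class. Third, although the dichotomy in Theorem \ref{main} holds for a whole interval of temperatures, both reductions rely on an exact balance. They say nothing about deciding these properties up to an arbitrary small perturbation of the interaction.
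\end{remark}

\end{document}
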